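\documentclass[12pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb}
\usepackage{hyperref}

\newtheorem{mainthm}{Theorem}
\newtheorem*{conjecture}{Equivariant Novikov conjecture}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\bbC}{\mathbb{C}}
\newcommand{\bbF}{\mathbb{F}}
\newcommand{\bbQ}{\mathbb{Q}}
\newcommand{\bbR}{\mathbb{R}}
\newcommand{\bbZ}{\mathbb{Z}}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\loc}{\operatorname{loc}}
\newcommand{\ch}{\operatorname{ch}}
\newcommand{\pr}{\operatorname{pr}}
\newcommand{\lra}{\longrightarrow}

\begin{document}

\title{Counterexamples to the equivariant Novikov conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The equivariant Novikov conjecture of Rosenberg and Weinberger concerns the class of the signature operator of a closed $G$-manifold, pushed forward to the equivariant K-homology of a finite equivariantly aspherical complex. It predicts that this class is preserved by every equivariant map that is an oriented homotopy equivalence.

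We show that the conjecture fails for every non-trivial finite group $G$. It fails even for isovariant homotopy equivalences, and even when the complex is the classifying space of the equivariant fundamental groupoid of the manifold. It fails rationally whenever $G$ has an element whose order is not a prime power. For the remaining finite groups we show that the rational statement follows from the strong Novikov conjecture.
\end{abstract}

\maketitle

\section{Introduction}

Hirzebruch's signature theorem exhibits one combination of Pontryagin numbers as an invariant of oriented homotopy type. Novikov conjectured that, in the presence of a fundamental group $\pi$, the same is true of the whole image of the homology $L$-class in $H_*(B\pi;\bbQ)$. In the analytic approach to this conjecture (see, e.g., \cite{Kas}) the $L$-class of a manifold $M$ is replaced by the K-homology class $[D_M]$ of its signature operator. If a compact Lie group $G$ acts on $M$ preserving the orientation, this class lies in $K^G_*(M)$ and its index is the $G$-signature of Atiyah and Singer \cite{ASi}. The $G$-signature is preserved by \emph{pseudoequivalences}, that is, by $G$-maps that are homotopy equivalences once the actions are forgotten.

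Rosenberg and Weinberger \cite{RW90} proposed a common extension of these two statements. A $G$-CW complex $X$ is \emph{$G$-aspherical} if every component of every fixed set $X^H$ is aspherical. Each $G$-manifold $M$ has a universal map to such a complex, the classifying space $B\pi(M)$ of its equivariant fundamental groupoid; see May's appendix to \cite{RW90}. This map is characterized by inducing an equivalence of fundamental groupoids $M^H\to B\pi(M)^H$ for every $H$.

\begin{conjecture}
Let $h:M_1\to M_0$ be an orientation preserving pseudoequivalence of closed, connected, oriented $G$-manifolds. Let $f:M_0\to X$ be a $G$-map to a $G$-aspherical complex such that $K^G_*(X)$ is finitely generated over $R(G)$. Then the class
\begin{equation*}
 \delta(h,f)=f_*h_*[D_{M_1}]-f_*[D_{M_0}]\in K^G_*(X)
\end{equation*}
is zero.
\end{conjecture}

The conjecture is usually stated either for $X=B\pi(M_0)$ or for a finite complex $X$; see \cite{RW90} and the survey \cite{Ros}. Our examples satisfy both requirements at once. The conjecture was proved in \cite{RW90} for isometric actions on complete manifolds of nonpositive curvature, and by Gong \cite{Gon} in the setting of Euclidean buildings. To our knowledge no counterexample was known.

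\begin{mainthm}\label{thm:main}
Let $G$ be a non-trivial finite group. There are closed, connected, oriented, smooth $G$-manifolds $M_0$, $M_1$ and an orientation preserving isovariant homotopy equivalence $h:M_1\to M_0$ such that:
\begin{itemize}
\item[i)] $B\pi(M_0)$ is $G$-homotopy equivalent to a finite $G$-CW complex;
\item[ii)] for the canonical map $f:M_0\to B\pi(M_0)$, the class $\delta(h,f)$ is non-zero, and remains so after inverting $2|G|$;
\item[iii)] if $G$ has an element whose order is not a prime power, then $\delta(h,f)$ has infinite order.
\end{itemize}
The manifolds can be chosen of odd or of even dimension.
\end{mainthm}

If $G$ is cyclic of order $p$ or $pq$, for distinct primes $p$ and $q$, the odd dimensional examples are simply connected and all of their fixed sets are connected.

The contribution of a single fixed component to the $G$-signature is not a homotopy invariant. This has been understood since the work of Atiyah and Bott on lens spaces \cite{AB}, and it shows that the conjecture needs some finiteness hypothesis: without one, $X$ could be the suspension of $EG$, which separates the two poles of a semifree linear sphere. For finite $X$, Smith theory rules out such targets, but it only controls mod $p$ homology and elements of $p$-power order. We exploit what it leaves uncontrolled, using the converses to Smith theory due to Jones \cite{Jon} and Oliver \cite{Oli} together with the Kan--Thurston construction \cite{KT}.

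Our second theorem says that, rationally and up to the strong Novikov conjecture, nothing else can go wrong. Let $X$ be a finite connected $G$-aspherical complex with fundamental group $\pi$. The lifts of the elements of $G$ to the universal cover $\widetilde X$ form an extension
\begin{equation*}
 1\lra\pi\lra\Gamma\lra G\lra 1,
\end{equation*}
and $\Gamma$ acts properly on $\widetilde X$. If $\underline E\Gamma$ is the universal space for proper actions \cite{BCH}, we obtain a $G$-map $c:X\to X^\flat=\underline E\Gamma/\pi$ and homomorphisms
\begin{equation}\label{eq:assembly}
 K^G_*(X)\xrightarrow{\ c_*\ }K^G_*(X^\flat)=K^\Gamma_*(\underline E\Gamma)
 \xrightarrow{\ \mu\ }K_*(C^*_{\max}\Gamma).
\end{equation}

\begin{mainthm}\label{thm:criterion}
Let $G$ be a finite group and $X$ a finite connected $G$-aspherical complex.
\begin{itemize}
\item[i)] If $c_*$ is not rationally injective, there are an orientation preserving isovariant homotopy equivalence $h$ of closed connected $G$-manifolds and a $G$-map $f$ to $X$ such that $\delta(h,f)$ has infinite order.
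\item[ii)] If $c_*$ and $\mu$ are rationally injective, then $\delta(h,f)$ has finite order for every orientation preserving pseudoequivalence $h$ and every $G$-map $f$ to $X$.
\item[iii)] For fixed $G$, the map $c_*$ is rationally injective for all $X$ if and only if every element of $G$ has prime power order.
\end{itemize}
\end{mainthm}

Part ii) is the argument of Rosenberg and Weinberger and is included for comparison. The dichotomy in part iii) parallels the one found by Brown \cite[Chapter IX]{Bro} and Leary \cite{Lea05} for finite subgroups of virtually torsion-free groups. Theorem \ref{thm:criterion} indicates that the conjecture should be stated in $K_*^G(X^\flat)$.

Our examples have no bearing on the classical Novikov conjecture. They are also independent of the recently announced failure of injectivity for the reduced assembly map \cite{OAI}: in our odd dimensional examples $\Gamma$ is finite or virtually free.

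Section \ref{sec:classes} recalls the properties of the signature class and derives a localization formula. Section \ref{sec:aspherical} constructs the target complexes and Section \ref{sec:equivalences} the homotopy equivalences. We prove Theorem \ref{thm:main} in Section \ref{sec:counter} and Theorem \ref{thm:criterion} in Section \ref{sec:rational}. In Section \ref{sec:further} we treat closed aspherical manifolds and circle actions.

\subsection*{Notation}
Except in \S\ref{sec:circle}, $G$ is finite. Manifolds are smooth and oriented unless we say otherwise, actions preserve orientations, and corners are rounded. We write $D(T)$ and $S(T)$ for the unit disk and sphere of a representation or vector bundle $T$. Actions on $\bbR^k$ and $\bbC^k$ are trivial. An equivariant map is \emph{isovariant} if it preserves isotropy groups. An isovariant homotopy equivalence is required to have an isovariant inverse and isovariant homotopies. A \emph{$1$-equivalence} is a map that induces an equivalence of fundamental groupoids.

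\section{K-homology classes of the equivariant signature operator}\label{sec:classes}

\subsection{Bordisms and products}
From now on we invert $2$ in all K-groups. We write $a\doteq b$ if $a=\pm2^kb$ for a factor $\pm 2^k$ that depends only on the dimensions of the manifolds involved. We use the following standard properties of the signature class; see \cite{Kas,RW90,RW06}.
\begin{itemize}
\item[(S1)] The class $f_*[D_M]\in K^G_*(X)$ is additive under disjoint unions and depends only on the oriented equivariant bordism class of $f:M\to X$.
\item[(S2)] $[D_{M\times N}]\doteq[D_M]\times[D_N]$, and $[D_{S^1}]$ generates $K_1(S^1)$.
\item[(S3)] The class $[D_M]$ is compatible with restriction to subgroups and, in locally finite K-homology, with restriction to invariant open subsets.
\item[(S4)] If $A$ is closed and stably parallelizable, then $\ch[D_A]\doteq[A]$.
\end{itemize}

\subsection{Localization}
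Let $C$ be a cyclic group of order $n\geq2$ with generator $g$, and put
\begin{equation*}
 \Lambda=\bbZ[e^{2\pi i/n},\tfrac1{2n}]\subseteq\bbC .
\end{equation*}
Evaluation of characters at $g$ identifies $\Lambda$ with the ring obtained from $R(C)$ by inverting $2n$ and the elements $1-\psi$, for the non-trivial one-dimensional characters $\psi$. For a finite $C$-complex $X$ the localization theorem gives an isomorphism
$K_*(X^C)\otimes\Lambda\cong K^C_*(X)\otimes_{R(C)}\Lambda$,
and similarly in K-theory \cite{ASe}. We obtain a natural map
\begin{equation*}
 \loc_g:K^C_*(X)\lra K_*(X^C)\otimes\Lambda .
\end{equation*}
If $C\subseteq G$ we apply $\loc_g$ to $K^G_*(X)$ by first restricting to $C$. We write $\ch_g$ for $\loc_g$ followed by the Chern character, and $\ch_1$ for the non-equivariant Chern character. These maps give a natural isomorphism \cite{BC}
\begin{equation}\label{eq:chern}
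 K^G_*(X)\otimes\bbC\cong\bigoplus_{(g)}H_*(X^g;\bbC)^{Z_G(g)},
\end{equation}
where the sum is over conjugacy classes. By passing to direct limits, \eqref{eq:chern} holds for all $G$-CW complexes.

\subsection{The contribution of a fixed component}
Let $B$ be a closed even dimensional manifold with trivial $C$-action. Let $\nu\to B$ be a sum of equivariant complex line bundles with first Chern classes $y_j$, on which $g$ acts by $e^{i\theta_j}\neq1$. If $B$ occurs as a fixed component with normal bundle $\nu$, its contribution to the $G$-signature formula \cite[\S6]{ASi} is
\begin{equation}\label{eq:lambda}
 \lambda_g(B,\nu)=\Big\langle L(B)\prod_j\coth\big(y_j+\tfrac{i\theta_j}2\big),[B]\Big\rangle ,
\end{equation}
where $L=1+p_1/3+\cdots$ is the Hirzebruch class. This number is multiplicative under products.

\begin{lemma}\label{lem:local}
Let $M$ be a closed $C$-manifold and $A$ a closed manifold with trivial action. Suppose that $F=B\times A$ is a union of components of $M^C$ with a neighborhood that is equivariantly and orientedly diffeomorphic to $\nu\times A$. Let $d_F\in K_*(F)\otimes\Lambda$ be the summand of $\loc_g[D_M]$ carried by $F$. Then $\lambda_g(B,\nu)\in\Lambda$ and
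\begin{equation*}
 (\pr_A)_*d_F\doteq\lambda_g(B,\nu)\,[D_A].
\end{equation*}
\end{lemma}

\begin{proof}
The localization theorem also holds for the locally finite K-homology of $\nu\times A$. By (S3), the class $d_F$ therefore depends only on this neighborhood. So we may assume that $M=R\times A$ with $R=S(\nu\oplus\bbR)$. The fixed set of $R$ consists of $B$ and a second copy $B'$. Let $b\in K_0(B)\otimes\Lambda$ be the summand of $\loc_g[D_R]$ carried by $B$. By (S2) we have $d_F\doteq b\times[D_A]$, and it remains to find the index of $b$.

By localization there is a class $e\in K^0_C(R)\otimes_{R(C)}\Lambda$ that restricts to $1$ on $B$ and to $0$ on $B'$. The index of $b$ is the pairing of $e$ with $[D_R]$. We compute this pairing with the Lefschetz formula of \cite{ASe,ASi} for twisted signature operators, which is $R(C)$-linear in the twisting class. The component $B'$ contributes zero, and $B$ contributes the untwisted term \eqref{eq:lambda}.
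\end{proof}

\section{Equivariantly aspherical complexes}\label{sec:aspherical}

\subsection{The Kan--Thurston construction}
We need a finite equivariant form of the Kan--Thurston theorem. A stronger statement is due to Leary \cite{Lea13}. We include a short proof along the lines of \cite{BDH,Mau}. It rests on the theorem of Baumslag, Dyer and Heller \cite[\S6]{BDH} that the fundamental group of a finite aspherical complex embeds in the fundamental group of a finite aspherical acyclic complex.

A simplicial action is \emph{admissible} if the stabilizer of each simplex fixes it pointwise. This can be arranged by a barycentric subdivision.

\begin{lemma}\label{lem:KT}
Let $K$ be a finite simplicial complex with an admissible $G$-action. There is a finite $G$-aspherical complex $\mathcal TK$ containing the $1$-skeleton of $K$, and a map $t:\mathcal TK\to K$ extending the inclusion of the $1$-skeleton, which restricts to an integral homology equivalence $(\mathcal TK)^H\to K^H$ for every subgroup $H$.
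\end{lemma}

\begin{proof}
We define a finite complex $\mathcal T\sigma$ for each simplex $\sigma$, by induction on its dimension. For a subcomplex $L$ we let $\mathcal TL$ be the union of the $\mathcal T\sigma$ with $\sigma\subseteq L$. Put $\mathcal T\sigma=\sigma$ if $\dim\sigma\leq1$.

If $\dim\sigma\geq2$, then $\mathcal T\partial\sigma$ is connected and aspherical, by the claim below applied in lower dimensions. Choose a $\pi_1$-injective cellular map from $\mathcal T\partial\sigma$ to a finite aspherical acyclic complex, and let $\mathcal T\sigma$ be its mapping cylinder. Do this for one simplex in each orbit, let $G_\sigma$ act trivially on $\mathcal T\sigma$, and attach $G\times_{G_\sigma}\mathcal T\sigma$. This makes sense because $G_\sigma$ fixes $\mathcal T\partial\sigma$ pointwise. The points of $\mathcal T\sigma\setminus\mathcal T\partial\sigma$ have isotropy group $G_\sigma$, so $(\mathcal TK)^H=\mathcal T(K^H)$.

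We claim that for all subcomplexes $L\subseteq L'$ the components of $\mathcal TL'$ are aspherical and $\mathcal TL\to\mathcal TL'$ is $\pi_1$-injective at every base point. We use induction on the number of simplices of $L'$, and may assume $L\neq L'$. Choose a maximal simplex $\sigma$ of $L'$ that is not in $L$, and let $L''$ be obtained by removing its interior. Then
\begin{equation*}
 \mathcal TL'=\mathcal TL''\cup_{\mathcal T\partial\sigma}\mathcal T\sigma .
\end{equation*}
All three pieces have aspherical components, and both inclusions of $\mathcal T\partial\sigma$ are $\pi_1$-injective. By Whitehead's theorem on graphs of aspherical spaces, $\mathcal TL'$ has aspherical components and $\mathcal TL''\to\mathcal TL'$ is $\pi_1$-injective. Since $L\subseteq L''$, the claim follows.

Finally, choose $t$ inductively so that $t(\mathcal T\sigma)\subseteq\sigma$. Each $\mathcal T\sigma$ is acyclic, so by the Mayer--Vietoris sequence $t:\mathcal TL\to L$ is a homology equivalence for every $L$.
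\end{proof}

\subsection{Essential loops in fixed sets}
We recall the two converses to Smith theory. A finite complex $Y$ is the fixed set of a finite contractible $C$-CW complex in each of the following cases:
\begin{itemize}
\item $C$ has prime order $p$ and $Y$ is $\bbF_p$-acyclic \cite{Jon};
\item the order of $C$ is not a prime power and $Y$ has Euler characteristic $1$ \cite{Oli}.
\end{itemize}

\begin{proposition}\label{prop:X}
Let $C$ be cyclic of order $p$ or $pq$, for distinct primes $p$ and $q$. In the first case let $\ell$ be a prime not dividing $2p$, and in the second case let $\ell=0$. There are a finite contractible $C$-aspherical complex $X$ with connected fixed sets, a loop $\gamma:S^1\to X^C$, and a $\Lambda$-linear map
\begin{equation*}
 K_1(X^C)\otimes\Lambda\lra\Lambda/\ell\Lambda
\end{equation*}
that sends $\gamma_*[D_{S^1}]$ to $1$.
\end{proposition}

\begin{proof}
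Let $Y$ be the Moore complex $S^1\cup_\ell D^2$ in the first case and $S^1\vee S^2$ in the second. By the results just quoted and equivariant simplicial approximation, there is a finite contractible simplicial complex $K$ with an admissible $C$-action and $K^C\simeq Y$. The fixed sets of the subgroups of prime order are connected by Smith theory. Hence all fixed sets of $K$, and of $\mathcal TK$, are connected.

The complex $\mathcal TK$ is acyclic. Attach finitely many free orbits of $2$-cells to make it simply connected. The reduced homology of the result is a finitely generated free $\bbZ C$-module in degree two. By the Hurewicz theorem we can attach free orbits of $3$-cells along a basis of this module. We obtain a finite contractible complex $X$ with $X^H=\mathcal T(K^H)$ for $H\neq1$. Thus $X$ is $C$-aspherical.

Let $\gamma$ be an edge loop in $K^C$ that generates $H_1(K^C)=\bbZ/\ell$. It is also a loop in $X^C$. As $Y$ is two-dimensional, $K_1(K^C)\otimes\Lambda\cong\Lambda/\ell\Lambda$ with generator $\gamma_*[D_{S^1}]$. The required map is induced by $t$.
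\end{proof}

\section{Homotopy equivalences that change local contributions}\label{sec:equivalences}

In this section $C$ is any cyclic group of order $n\geq2$, and $\chi:C\to U(1)$ is a faithful character.

\subsection{Bundles over a homotopy projective space}\label{sec:bundles}
Let $Q_0=\CP^3$ and let $x\in H^2(Q_0)$ be the hyperplane class, so that $p_1(Q_0)=4x^2$. By Wall's classification of simply connected spin $6$-manifolds \cite{Wal}, there is a closed smooth manifold $Q_1$ with an orientation preserving homotopy equivalence $k:Q_1\to Q_0$ and $p_1(Q_1)=28\,k^*x^2$. Identifying cohomology rings by $k$, we have
\begin{equation}\label{eq:deltaL}
 L(Q_1)-L(Q_0)=8x^2 .
\end{equation}

Since $k$ has degree one, we may assume that it identifies a disk $D^6\subseteq Q_1$ with a disk in $Q_0$ and maps the complement to the complement. The map of closed complements is a homology equivalence of simply connected spaces and is the identity on the boundary. It is therefore a homotopy equivalence relative to the boundary.

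Let $E_0\to Q_0$ be the principal $U(1)$-bundle with Chern class $x$, trivialized over $D^6$, and let $E_1=k^*E_0$. By the covering homotopy property, the bundle map $E_1\to E_0$ is a $U(1)$-homotopy equivalence. The map, its inverse and the homotopies can be taken to be the identity over $D^6$ and to preserve the part over the closed complement.

Let $W$ be a compact manifold with boundary $A$. The circle acts on
\begin{equation*}
 Z=\partial(D^2\times W)=(D^2\times A)\cup(S^1\times W)
\end{equation*}
by rotating $D^2$. The fixed set is $A$, and the action is free elsewhere. For a closed $C$-manifold $U$ put
\begin{equation}\label{eq:P}
 P_i=(E_i\times_{U(1)}Z)\times U,\qquad i=0,1,
\end{equation}
where $C$ acts on the fibers $Z$ through $\chi$. The $C$-action is free outside $Q_i\times A\times U$.

The bundle map induces an orientation preserving isovariant homotopy equivalence
\begin{equation*}
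 \widetilde k:P_1\lra P_0 .
\end{equation*}
Both manifolds contain the open set $O=\operatorname{int}D^6\times Z\times U$. The map $\widetilde k$, its inverse and the homotopies are the identity on $O$ and preserve its complement. Consequently, \emph{if the same equivariant cutting and pasting is carried out inside $O$ in $P_0$ and $P_1$, then $\widetilde k$ induces an isovariant homotopy equivalence of the resulting manifolds.}

\subsection{Prescribing a tangent representation}
The factor $U$ will be used to enlarge the tangent representations at the fixed points.

\begin{lemma}\label{lem:U}
For each character $\psi:C\to U(1)$ there is a closed complex $C$-manifold $U_\psi$ with the following properties.
\begin{itemize}
\item[i)] Every fixed set $U_\psi^H$ is non-empty, connected and simply connected.
\item[ii)] The tangent representation at a point of $U^C_\psi$ is $\psi\oplus\bbC$ or $\psi\oplus\bbC^2$.
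\item[iii)] For each generator $g$ of $C$, the contribution $s_\psi(g)$ of $U^C_\psi$, given by \eqref{eq:lambda}, is non-zero. Moreover $s_\chi$ takes distinct values at distinct generators.
\end{itemize}
\end{lemma}

\begin{proof}
Let $m$ be the order of $\psi$. If $m=1$, take $\CP^2$ with the trivial action; then $s_\psi=1$. Otherwise take the Fermat hypersurface
\begin{equation*}
 U_\psi=\{z_0^m+\cdots+z_d^m=0\}\subseteq\CP^d,
\end{equation*}
with $d=3$ if $m=2$ and $d=4$ if $m\geq3$, and let $C$ act on $z_0$ through $\psi$. A subgroup either acts trivially or has the hyperplane section $\{z_0=0\}$ as its fixed set. The normal bundle of this section is $\mathcal O(1)$, and $C$ acts on it by $\psi$. The section is a conic if $m=2$, and a smooth surface of degree $m$ in $\CP^3$ if $m\geq3$. With the Lefschetz hyperplane theorem this gives i) and ii).

If $m=2$ then $\coth(y+i\pi/2)=\tanh y$, so $s_\psi(g)=2$. If $m\geq3$, write $\psi(g)=e^{i\theta}$ and $\tau=\cot(\theta/2)$. Then $\tau\neq0$ and
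\begin{equation}\label{eq:coth}
 \coth(y+\tfrac{i\theta}2)=-i\tau+(1+\tau^2)y+i\tau(1+\tau^2)y^2+\cdots .
\end{equation}
On the fixed surface $y^2$ evaluates to $m$, and the signature is $m(4-m^2)/3$. Hence
\begin{equation*}
 s_\psi(g)=im\tau\Big(\frac{m^2-1}3+\tau^2\Big).
\end{equation*}
This is non-zero and is an injective function of the real number $\tau$, which proves iii).
\end{proof}

For a product $U$ of manifolds $U_\psi$ we write $s_U(g)$ for the product of the numbers $s_\psi(g)$.

\subsection{The difference of the signature classes}

\begin{proposition}\label{prop:difference}
Let $U$ be a product of manifolds $U_\psi$ and let $P_0$, $P_1$ be as in \eqref{eq:P}. Let $\Phi:P_0\to X$ be a $C$-map to a finite complex. Assume that its restriction to $P_0^C=Q_0\times A\times U^C$ is $\alpha\circ\pr_A$ for a map $\alpha:A\to X^C$. Then for each generator $g$ of $C$,
\begin{equation*}
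 \loc_g\delta(\widetilde k,\Phi)\doteq\kappa(g)\,s_U(g)\,\alpha_*[D_A],
 \qquad\text{where }\ \kappa(g)=\frac{32}{|1-\chi(g)|^2}.
\end{equation*}
The number $\kappa(g)$ is a unit in $\Lambda$.
\end{proposition}

\begin{proof}
Write $\chi(g)=e^{i\theta}$. Apply Lemma \ref{lem:local} to $P_i$ with $B=Q_i\times U^C$. The image of $\loc_g[D_{P_i}]$ in $K_*(X^C)\otimes\Lambda$ is, up to the same factor $\pm2^k$ for $i=0,1$,
\begin{equation*}
 \big\langle L(Q_i)\coth(x+\tfrac{i\theta}2),[Q_i]\big\rangle\,s_U(g)\,\alpha_*[D_A].
\end{equation*}
By \eqref{eq:deltaL} and \eqref{eq:coth}, which also holds for $\theta=\pi$, the two brackets differ by
$8(1+\cot^2(\theta/2))=\kappa(g)$. Finally, $1-\chi(g)$ and its conjugate divide $n$, so they are units in $\Lambda$.
\end{proof}

\section{The counterexamples}\label{sec:counter}

\subsection{Cyclic groups}\label{sec:cyclic}
Let $C$ be cyclic of order $p$ or $pq$, with generator $g$. If the order is $pq$, put $\ell=0$. If it is $p$, choose a prime $\ell\nmid2p$ such that each of the finitely many non-zero numbers $s_\psi(g)$ is invertible in $\Lambda/\ell\Lambda$. All but finitely many primes have this property. In both cases
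\begin{equation}\label{eq:nonzero}
 s_U(g)\neq0\ \text{ in }\Lambda/\ell\Lambda\quad\text{for every product $U$ of manifolds $U_\psi$.}
\end{equation}

Let $X$ and $\gamma$ be given by Proposition \ref{prop:X}. Embed a simplicial model of $X$ in the complex permutation representation $T_0$ on its vertices, and let $N_0\subseteq T_0$ be a smooth invariant regular neighborhood. Thus $N_0$ is a compact $C$-manifold with tangent bundle $N_0\times T_0$, and it is $C$-homotopy equivalent to $X$. Write $T_0=\psi_1\oplus\cdots\oplus\psi_r$ as a sum of characters and put
\begin{equation*}
 U=U_{\psi_1}\times\cdots\times U_{\psi_r}.
\end{equation*}

Form $P_0$ and $P_1$ from this $U$ and from $W=S^1\times[0,1]$. Here $A$ consists of two circles and
\begin{equation*}
 Z=S(\chi\oplus\bbR)\times S^1 .
\end{equation*}
Let $\alpha:A\to X^C$ be $\gamma$ on one circle and constant on the other. The map $\alpha\circ\pr_A:Q_0\times A\times U\to X$ is equivariant. Since $C$ acts freely on the rest of $P_0$ and $X$ is contractible, it extends to a $C$-map $\Phi:P_0\to X$.

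The constant circle contributes nothing to $\alpha_*[D_A]$, because $K_1$ of a point vanishes. Proposition \ref{prop:difference} therefore gives
\begin{equation}\label{eq:delta}
 \loc_g\delta(\widetilde k,\Phi)\doteq\kappa(g)\,s_U(g)\,\gamma_*[D_{S^1}].
\end{equation}
By \eqref{eq:nonzero} and Proposition \ref{prop:X}, this class has non-zero image in $\Lambda/\ell\Lambda$. If $C$ has order $pq$ then $\Lambda/\ell\Lambda=\Lambda$, so the class has infinite order.

This already contradicts the conjecture for the finite $C$-aspherical complex $X$.

\subsection{Realizing the fundamental groupoid}\label{sec:groupoid}
We now modify the $P_i$ so that $X$ becomes the classifying space of their equivariant fundamental groupoid.

Choose $u\in U^C$ and put $T=\bbR^6\oplus T_uU$. By Lemma \ref{lem:U},
\begin{equation*}
 T\cong T_0\oplus\bbR\oplus\bbR^j\quad\text{for some }j\geq5 .
\end{equation*}
The fiber $\{0\}\times Z\times\{u\}$ has an invariant tubular neighborhood $Z\times D(T)$ inside $O$. Let $\varphi:Z\to X$ be the restriction of $\Phi$ to this fiber. After an equivariant homotopy we may assume that $\Phi=\varphi\circ\pr_Z$ on $Z\times D(T)$.

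Next we embed $Z\times D(T)$ in a closed manifold that has the right fundamental groupoid. The boundary of a tubular neighborhood of a small sphere $S(\chi\oplus\bbR)$ in $\chi\oplus\bbR^2$ is a copy of $Z$. This gives an equivariant embedding $\iota:Z\to\operatorname{int}D(\chi\oplus\bbR^2)$ with normal bundle $Z\times\bbR$. Let $\varphi':Z\to\operatorname{int}N_0$ be a smooth $C$-map in the homotopy class corresponding to $\varphi$. Then $(\varphi',\iota,0)$ embeds $Z$ in
\begin{equation*}
 N=N_0\times D(\chi\oplus\bbR^2)\times D^j
\end{equation*}
with normal bundle $Z\times(T_0\oplus\bbR\oplus\bbR^j)=Z\times T$.

Hence the closed manifold $V=\partial(N\times[0,1])$ contains $Z\times D(T)$. Let $\rho:V\to N_0\simeq X$ be the projection, deformed so that $\rho=\varphi\circ\pr_Z$ on $Z\times D(T)$. Each fixed set $V^H$ is the boundary of the product of $N_0^H$ with a disk of dimension at least three. So $\rho:V^H\to X^H$ is a $1$-equivalence for every $H$.

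Let $V^\circ$ and $P_i^\circ$ be obtained by removing $Z\times\operatorname{int}D(T)$. Orient $V$ so that the two copies of $Z\times D(T)$ have opposite orientations, and put
\begin{equation*}
 M_i=V^\circ\cup_{Z\times S(T)}P_i^\circ .
\end{equation*}
As noted in \S\ref{sec:bundles}, $\widetilde k$ induces an isovariant homotopy equivalence $h:M_1\to M_0$. The maps $\rho$ and $\Phi$ fit together to give $f:M_0\to X$.

\begin{lemma}\label{lem:fibersum}
The map $f:M_0^H\to X^H$ is a $1$-equivalence for every $H\subseteq C$, and $\delta(h,f)=\delta(\widetilde k,\Phi)$.
\end{lemma}

\begin{proof}
The inclusion of the fiber $Z^H\to P_0^H$ is a $1$-equivalence. Indeed, if $H\neq1$ then $Z^H=A$ and $P_0^H=Q_0\times A\times U^H$, where $Q_0\times U^H$ is simply connected. If $H=1$, then $P_0$ is the product of $S^1$, $U$ and a $2$-sphere bundle over $Q_0$, and the last two factors are simply connected.

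Since $\dim T^H\geq6$, general position shows that
\begin{equation*}
 Z^H\times S(T^H)\lra(P_0^\circ)^H\qquad\text{and}\qquad(V^\circ)^H\lra V^H
\end{equation*}
are $1$-equivalences. By van Kampen's theorem, $(V^\circ)^H\to M_0^H$ is a $1$-equivalence as well. The maps $f$ and $\rho$ agree on $V^\circ$, and the first assertion follows.

Attach $Z\times D(T)\times[0,1]$ to one end of $(V\sqcup P_i)\times[0,1]$ along the two copies of $Z\times D(T)$, and map it to $X$ by $\varphi\circ\pr_Z$. This is an equivariant bordism over $X$ from $V\sqcup P_i$ to $M_i$. The second assertion follows from (S1), since the contribution of $V$ cancels in the difference.
\end{proof}

Thus $X$ is a model for $B\pi(M_0)$. In particular $M_0$ is simply connected and its fixed sets are connected. Together with \eqref{eq:delta}, this proves Theorem \ref{thm:main} for $C$, with manifolds of odd dimension $9+\dim U$.

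\subsection{Arbitrary finite groups}\label{sec:general}

\begin{proof}[Proof of Theorem \ref{thm:main}]
If $G$ has an element whose order is not a prime power, let $C\subseteq G$ be cyclic of order $pq$. Otherwise let $C$ have prime order. Take the examples just constructed for $C$ and induce them to $G$. The manifolds $G\times_CM_i$ may be disconnected, and we connect them as follows.

Choose generators $a_1,\dots,a_s$ of $G$. In the free part of $V^\circ$ choose small disks $D_1,D_1',\dots,D_s,D_s'$ all of whose translates are disjoint. We may assume that $f$ is constant on each disk. For every $b\in G$ and every $j$, perform the oriented $0$-surgery on $G\times_CM_i$ that joins $bD_j$ to $ba_jD_j'$. This gives connected $G$-manifolds $M_i^+$ and an isovariant homotopy equivalence $h^+:M_1^+\to M_0^+$.

Attach the corresponding free orbits of $1$-cells to $G\times_CX$, and call the result $X^+$. Let $f^+:M_0^+\to X^+$ be the map that sends each new tube to the corresponding $1$-cell.

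The fixed sets of non-trivial subgroups are not affected by these operations. Since $X$ is contractible and $M_0$ is simply connected, $X^+$ is homotopy equivalent to a graph and $f^+$ is a $1$-equivalence. So the finite complex $X^+$ is a model for $B\pi(M_0^+)$.

By (S1), the class $\delta(h^+,f^+)$ can be computed from the manifolds $G\times_CM_i$ before the surgeries. The fixed set $(X^+)^C$ has $X^C$ as the component over the identity coset. The summand of $\loc_g\delta(h^+,f^+)$ carried by this component is the class \eqref{eq:delta}. It has non-zero image in $\Lambda/\ell\Lambda$, and when $\ell\neq0$ we may choose $\ell$ prime to $|G|$. This proves ii) and iii).

For even dimensional examples, multiply the manifolds and $X^+$ by a circle with trivial action. By (S2) the difference class is multiplied by $[D_{S^1}]$, and this operation is split injective.
\end{proof}

\section{The rational form of the conjecture}\label{sec:rational}

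In this section we prove Theorem \ref{thm:criterion}. The group $\pi$ is torsion-free, because $X$ is aspherical and finite dimensional. Hence $\pi$ acts freely on $\underline E\Gamma$, and $c:X\to X^\flat$ is a homotopy equivalence once the actions are forgotten.

\subsection{Realizing the kernel}

\begin{proof}[Proof of Theorem \ref{thm:criterion} i)]
By \eqref{eq:chern} there are an element $g\in G$ and a non-zero homogeneous class $a\in H_*(X^g;\bbQ)^{Z_G(g)}$ that maps to zero in $H_*((X^\flat)^g;\bbQ)$. Necessarily $g\neq1$. Let $C$ be the group generated by $g$, with a faithful character $\chi$.

Framed bordism agrees rationally with homology. After replacing $a$ by a multiple we can therefore find a compact stably parallelizable manifold $W$, with boundary $A$, and a map $\alpha:A\to X^g$ such that $\alpha_*[A]=a$ and $c\circ\alpha$ extends to a map $W\to(X^\flat)^g$.

Put $Z=\partial(D^2\times W)$. The composition
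\begin{equation*}
 E_0\times_{U(1)}Z\lra W\lra X^\flat
\end{equation*}
is $C$-equivariant, and on $Q_0\times A$ it lifts to the map $\alpha\circ\pr_A$ into $X$. The group $C$ acts freely outside $Q_0\times A$, and $c$ is a non-equivariant homotopy equivalence. So $\alpha\circ\pr_A$ extends to a $C$-map $E_0\times_{U(1)}Z\to X$.

For $r\geq0$, form $P_0$ and $P_1$ with $U=(U_\chi)^r$, and map $P_0$ to $X$ through its first factor. Inducing to $G$ gives an isovariant homotopy equivalence $G\times_CP_1\to G\times_CP_0$ and a $G$-map $G\times_CP_0\to X$. Let $\delta_r\in K^G_*(X)$ be the difference class. Since $X$ is connected, we can make the manifolds connected by free $0$-surgeries over $X$ inside $G\times_CO$, and this does not change $\delta_r$.

The cosets $bC$ fixed by $g$ are those with $b\in N_G(C)$. Proposition \ref{prop:difference} and (S4) give
\begin{equation*}
 \ch_g\delta_r\doteq\sum_{bC\in N_G(C)/C}\kappa(b^{-1}gb)\,s_\chi(b^{-1}gb)^r\;b_*a .
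\end{equation*}
Suppose that this vanishes for all $r\geq0$. By Lemma \ref{lem:U}, $s_\chi$ separates the generators of $C$. By Vandermonde's determinant, the terms with $b^{-1}gb=g$ must then sum to zero. For $r=0$ their sum is $\kappa(g)\,[Z_G(g):C]\,a$, which is not zero. Hence some $\delta_r$ has infinite order.
\end{proof}

\subsection{The assembly map}

\begin{proof}[Proof of Theorem \ref{thm:criterion} ii)]
The image of $f_*[D_M]$ under \eqref{eq:assembly} is the $\Gamma$-index of the signature operator on the covering $f^*\widetilde X$. Rosenberg and Weinberger showed that this index is invariant under orientation preserving pseudoequivalences \cite[\S3]{RW90}. (The underlying reason is that a pseudoequivalence induces a homotopy equivalence between the chain complexes of the coverings, which are finite complexes of projective $\bbC\Gamma$-modules.) Thus $\mu c_*\delta(h,f)=0$, and the assertion follows.
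\end{proof}

\subsection{Elements of prime power order}

\begin{proof}[Proof of Theorem \ref{thm:criterion} iii)]
Suppose that the order of $g\in G$ is a power of a prime $p$. Let $\mathcal S$ be the set of lifts of $g$ to $\Gamma$ that have finite order. As $\pi$ is torsion-free, each of them has the same order as $g$. As $\pi$ acts freely on $\widetilde X$ and $\underline E\Gamma$, the map $X^g\to(X^\flat)^g$ is the quotient by $\pi$ of a map of free $\pi$-complexes
\begin{equation*}
 \bigsqcup_{s\in\mathcal S}\widetilde X^s\lra\bigsqcup_{s\in\mathcal S}(\underline E\Gamma)^s .
\end{equation*}
Each $(\underline E\Gamma)^s$ is contractible. Each $\widetilde X^s$ is non-empty and $\bbF_p$-acyclic by Smith theory \cite[\S VII.10]{Bro}, since $\widetilde X$ is contractible and finite dimensional. So the displayed map is an $\bbF_p$-homology equivalence, and hence so is its quotient $X^g\to(X^\flat)^g$.

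It follows that the relative groups $H_{*+1}((X^\flat)^g,X^g;\bbZ)$ are $p$-divisible. Their images in the finitely generated groups $H_*(X^g;\bbZ)$ are then $p$-divisible, and therefore finite. Thus $H_*(X^g;\bbQ)\to H_*((X^\flat)^g;\bbQ)$ is injective. If every element of $G$ has prime power order, \eqref{eq:chern} shows that $c_*$ is rationally injective.

Conversely, let $g\in G$ have order $pq$, and consider the complex $X^+$ of \S\ref{sec:general}. The loop $\gamma$ lies in a contractible subcomplex, so it lifts to a loop in the universal cover. This lifted loop is fixed by a lift $s$ of $g$, and it contracts in $(\underline E\Gamma)^s$. The translates of $\gamma$ by $Z_G(g)/C$ lie in distinct components of $(X^+)^g$, and $[\gamma]$ has infinite order in $H_1(X^C)$. Their sum is therefore a non-zero $Z_G(g)$-invariant rational class in the kernel of $c_*$.
\end{proof}

\section{Further consequences}\label{sec:further}

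\subsection{Closed aspherical manifolds}
In the theorem of Rosenberg and Weinberger, nonpositive curvature cannot be replaced by asphericity of the fixed sets.

\begin{corollary}
For every non-trivial finite group $G$, the conjecture fails for some $G$-aspherical $X$ that is a closed PL manifold with a PL action. It fails rationally if $G$ has an element whose order is not a prime power.
\end{corollary}

\begin{proof}
We apply Davis's reflection trick \cite[\S11.1]{Dav} equivariantly. Let $N$ be a compact regular neighborhood of $X^+$ in a representation. Let $L$ be the barycentric subdivision of an invariant triangulation of $\partial N$. Then $L$ is a flag complex and the action on it is admissible. Let $I$ be its vertex set, and for $y\in N$ let $I(y)$ be the set of vertices whose dual cells contain $y$. Put
\begin{equation*}
 \mathcal U(N,L)=\big((\bbZ/2)^I\times N\big)/\sim,\qquad
 (w,y)\sim(w',y)\ \text{ if }\ w-w'\in(\bbZ/2)^{I(y)} .
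\end{equation*}
By Davis's theorem this is a closed aspherical manifold. The group $G$ acts on it diagonally.

If $y\in N^H$, then $I(y)$ spans an $H$-invariant simplex or is empty, so $H$ fixes it pointwise. Hence $[w,y]$ is fixed by $H$ exactly when $y$ and $w$ are both fixed. It follows that $\mathcal U(N,L)^H$ is a disjoint union of copies of $\mathcal U(N^H,L^H)$. The components of $N^H$ are aspherical and $L^H$ is a flag triangulation of $\partial N^H$, so these copies have aspherical components.

Finally, $N$ is an equivariant retract of $\mathcal U(N,L)$. So $K^G_*(X^+)\to K^G_*(\mathcal U(N,L))$ is split injective, and the corollary follows from Theorem \ref{thm:main}.
\end{proof}

\subsection{Circle actions}\label{sec:circle}

\begin{corollary}
The conjecture fails rationally for $G=U(1)$, with $X=B\pi(M_0)$ a finite $U(1)$-CW complex.
\end{corollary}

\begin{proof}
Let $C\subseteq U(1)$ have order $6$, and induce the examples of \S\ref{sec:groupoid} from $C$ to $U(1)$. The non-empty fixed sets of $U(1)\times_CX$ are the mapping tori $U(1)\times_CX^H$, for $H\subseteq C$, and these are aspherical. The map from $U(1)\times_CM_0$ is a $1$-equivalence on each fixed set, so $U(1)\times_CX$ is the classifying space of its equivariant fundamental groupoid.

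Restrict the difference class to the subgroup $C$, and then to the preimage $J\times X$ of an open interval $J\subseteq U(1)/C$. By (S2) and (S3) the result is, up to sign and a power of $2$, the suspension of $\delta(h,f)$. This class has infinite order.
\end{proof}

\end{document}
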